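# Every higher-rank graph C\*-algebra has finite nuclear dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the nuclear dimension of the C\*-algebra of any finitely aligned $k$-graph is bounded by a cubic polynomial in $k$. No finiteness, aperiodicity or simplicity hypothesis is needed. Consequently every simple non-elementary $k$-graph algebra is $\mathcal Z$-stable and classifiable. These results follow from a theorem on étale groupoids, which also covers twisted algebras and commuting local homeomorphisms of finite-dimensional spaces.

## 1. Introduction

Pask, Rennie and Sims [PRS] constructed $(k,\infty)$-summable spectral triples over $k$-graph algebras with a faithful graph trace, treating these algebras as noncommutative spaces of dimension $k$. They determined the structure of the algebra only for a class of examples that are Morita equivalent to commutative algebras.

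The intrinsic notion of dimension for nuclear C\*-algebras is the nuclear dimension of Winter and Zacharias [WZ]. Its finiteness is the regularity hypothesis in the classification of simple C\*-algebras by $K$-theory and traces. We show that it is always finite for $k$-graph algebras, and is controlled by $k$ alone.

### Previous results

* For $k=1$, Evington, Faurot and Schafhauser [EFS] recently proved that every graph algebra has nuclear dimension at most $2$. They report that J. Wu and V. Wu independently obtained a slightly weaker bound. The proof in [EFS] reduces to finite graphs and builds the algebra by extensions from $\mathbb C$, $C(\mathbb T)$ and Kirchberg algebras. No such description is available in higher rank.
* For $k\ge2$, Pask [Pa], using [BGSW], obtained nuclear dimension one for purely infinite $k$-graph algebras of topological dimension zero. Stable finiteness and pure infiniteness were studied in [CHS, PSS].
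* Finite nuclear dimension is known for groupoids with finite dynamic asymptotic dimension and finite-dimensional unit space [GWY, BöL]. This hypothesis excludes isotropy of infinite order. It is also known for actions of $\mathbb Z^k$ by homeomorphisms of finite-dimensional spaces, by Szabó [Sz] in the free case and Hirshberg and Wu [HW1, HW2] in general.
* For *minimal* amenable ample groupoids there are recent comparison and dichotomy theorems [G1, G2].

To my knowledge, finiteness of nuclear dimension was open for every $k\geq2$, even for finite $2$-graphs.

### New results

Put
$$D(k)=\tfrac16(k+1)(k+2)(k+9).$$
Call a groupoid *locally finite* if every compact subset generates a relatively compact subgroupoid.

**Theorem A.** *Let $G$ be a second countable locally compact Hausdorff étale groupoid with unit space $X$. Let $c:G\to\mathbb Z^k$ be a continuous homomorphism whose kernel is principal and locally finite. Then*
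$$\dim_{\rm nuc}C^*(G)+1\le D(k)\,(\dim X+1).$$
*For every continuous $\mathbb T$-valued $2$-cocycle $\sigma$, the same estimate holds for $C^*(G,\sigma)$ with $2D(k)$ in place of $D(k)$.*

**Theorem B.** *Every finitely aligned $k$-graph $\Lambda$ satisfies $\dim_{\rm nuc}C^*(\Lambda)<D(k)$. Every twisted C\*-algebra of a row-finite $k$-graph without sources has nuclear dimension less than $2D(k)$.*

**Corollary C.** *Let $A$ be a simple non-elementary algebra as in Theorem B, or as in Theorem A with $\dim X<\infty$. Then $A$ is $\mathcal Z$-stable, has nuclear dimension at most one, and satisfies the UCT. In particular, the unital such algebras are classified by $K$-theory and traces.*

*Suppose moreover that $A=C^*(\Lambda)$ with $\Lambda$ row-finite and locally convex. If $\Lambda$ has a faithful graph trace, then every unital corner of $A$ is approximately subhomogeneous. Otherwise $A$ is a Kirchberg algebra.*

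The dichotomy between stable finiteness and pure infiniteness in the last statement can also be obtained from [G1].

Any bound in Theorem B must grow with $k$, since $C(\mathbb T^k)$ is a $k$-graph algebra. Our constant is not optimal, and for $1$-graphs it is weaker than that of [EFS].

### Method

The compact subgroupoids of $\ker c$ can grow arbitrarily fast. The usual marker constructions need some control of this growth; compare the bounded-to-one hypothesis in [SWY]. We therefore split the unit space in two.

Where the growth is slow, a marker algorithm works. Where it is fast, the large finite orbits serve as a source of randomness, and we obtain towers covering all but a small part of each such orbit. The uncovered part is absorbed by conjugating with an almost central unitary. The estimates are uniform enough to allow an induction on the rank of the isotropy.

Several ingredients are adapted from elsewhere:

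* The marker lemma combines Cole–Vishkin colour reduction [CV] with the orthogonal markers of Gao and Jackson [GJ]. For distributed algorithms in dynamics, see [Be].
* The rounding argument in Step 3 of Section 5 is as in [BG].
* Averaging partial isometries with orthogonal ranges comes from Matui and Sato [MS].
* Absorption into a positive element of full spectrum is inspired by [SWW]. A related absorption, using $KK$-theory, appears in [EFS].
* Treating short periods separately goes back to [HW1].

## 2. Preliminaries

### Approximations

A finite subset $\mathcal F$ of a C\*-algebra $A$ is *$(n,\varepsilon)$-approximable* if there are finite-dimensional algebras $F_1,\dots,F_n$, completely positive contractive (c.p.c.) maps $\psi_i:A\to F_i$, and c.p.c. order zero maps $\varphi_i:F_i\to A$ with
$$\Big\|a-\sum_i\varphi_i\psi_i(a)\Big\|<\varepsilon\qquad(a\in\mathcal F).$$
Thus $\dim_{\rm nuc}A<n$ exactly when every finite set is $(n,\varepsilon)$-approximable for every $\varepsilon>0$. We use three standard facts.

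* **(A1)** Approximability in a subalgebra implies approximability in $A$, by Arveson's extension theorem. Moving the elements of $\mathcal F$ by at most $\delta$ increases the error by at most $(n+1)\delta$.
* **(A2)** Suppose that $\theta_l:A\to A$ are c.p.c., that $\theta_l(\mathcal F)$ is $(n_l,\varepsilon_l)$-approximable, and that $\|a-\sum_l\theta_l(a)\|\le\delta$ on $\mathcal F$. Then $\mathcal F$ is $(\sum n_l,\delta+\sum\varepsilon_l)$-approximable.
* **(A3)** C.p.c. order zero maps with finite-dimensional domain lift along quotient maps to maps of the same kind (see [WZ]).

**Lemma 2.1.** *Let $A$ be unital and separable, and let $\pi:A\to A/I$ be a quotient map. Let $(1-t_l)$ be a quasicentral approximate unit for $I$. If $\pi(\mathcal F)$ is $(n,\varepsilon)$-approximable, then so is $\mathcal Ft_l$ for large $l$.*

*Proof.* Lift the maps $\varphi_i$ to order zero maps $\tilde\varphi_i$ into $A$. The map $x\mapsto(\tilde\varphi_i(x)t_l)_l$ into $\ell^\infty(A)/c_0(A)$ is c.p.c. order zero. It therefore lifts to a sequence of c.p.c. order zero maps $\varphi_{i,l}$. Since $\pi(at_l)=\pi(a)$,
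$$\lim_l\Big\|at_l-\sum_i\varphi_{i,l}\psi_i\pi(at_l)\Big\|
=\lim_l\Big\|\Big(a-\sum_i\tilde\varphi_i\psi_i\pi(a)\Big)t_l\Big\|
=\Big\|\pi(a)-\sum_i\varphi_i\psi_i\pi(a)\Big\|<\varepsilon.\qquad\square$$

The next lemma is well known.

**Lemma 2.2.** *Let $Y$ be compact metrizable, and let $A$ be a unital $C(Y)$-algebra whose fibres have nuclear dimension less than $n$. Then $\dim_{\rm nuc}A<n(\dim Y+1)$.*

*Proof.* Lift approximations from each fibre by (A3). By upper semicontinuity of the fibre norms, they remain valid over a neighbourhood. Refine these neighbourhoods to a finite open cover consisting of $\dim Y+1$ families of disjoint sets. Multiply the order zero maps by a subordinate partition of unity. $\square$

A twisted group algebra of $\mathbb Z^j$ is a $C(\mathbb T^l)$-algebra with simple fibres, for some $l\le j$ [Sl]. Each fibre is a quotient of the C\*-algebra of a finitely generated nilpotent group. It therefore has finite nuclear dimension [EM], and hence nuclear dimension at most one [CETWW]. By Lemma 2.2, the twisted group algebra has nuclear dimension less than $2(j+1)$.

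### Groupoids

Call $(G,c)$ *admissible* if it satisfies the hypotheses of Theorem A, and call $c(\gamma)$ the *degree* of $\gamma$. Since $\ker c$ is principal,
$$\text{an arrow is determined by its range, source and degree.}\tag{2.1}$$
The kernel is amenable, since its reduced algebra is an inductive limit of subhomogeneous algebras. Hence $G$ is amenable [Sp, Proposition 9.3].

Fix a normalised cocycle $\sigma$. Through Section 7 we suppress it, writing $C^*(G')$ for $C^*(G',\sigma)$. Put
$$\nu_j=j+1\ \text{ if $\sigma$ is trivial},\qquad \nu_j=2(j+1)\ \text{ otherwise}.$$
Open subgroupoids give subalgebras, and closed invariant sets of units give the usual short exact sequences. On $C_c(G)$ the supremum norm is at most the C\*-norm, with equality for functions supported on a bisection.

A continuous function $g:X\to[0,1]$ is *$\eta$-slow on $K\subset G$* if $|g(r\gamma)-g(s\gamma)|\le\eta$ for all $\gamma\in K$. Suppose this holds and $K$ is a union of $q$ compact open bisections. If $a$ is supported in $K$ and $\sup|a|\le1$, then
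$$\|[g,a]\|\le q\eta,\qquad\|g^{1/2}ag^{1/2}-ag\|\le q\eta^{1/2}.\tag{2.2}$$

We use the supremum norm on $\mathbb Z^d$ and write $[R]=\{-R,\dots,R\}^d$. A *box* is a product of finite intervals.

## 3. Cells

In Sections 3–6, $(G,c)$ is admissible and $X$ is compact and zero-dimensional.

A subgroup $H\le\mathbb Z^k$ is *central* if, for each $h\in H$, there is a compact open bisection $z_h$ with source $X$ consisting of isotropy arrows of degree $h$. By (2.1), $z_hz_{h'}=z_{h+h'}$, and $z_h$ commutes with every arrow. The zero subgroup is always central.

Fix a central subgroup $H$ of rank $j$, and put
$$d=k-j,\qquad \bar H=\mathbb QH\cap\mathbb Z^k,\qquad \iota=[\bar H:H].$$
Let $\bar c:G\to\mathbb Z^k/\bar H\cong\mathbb Z^d$ be the homomorphism induced by $c$.

An *alphabet* is a finite family $\mathcal U$ of compact open bisections, each of constant degree. We require that it be closed under inverses, and that it contain $X$ and the $z_h$ for $h$ in a generating set of $H$. Put $K=\bigcup\mathcal U$.

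For a word $\alpha$ in $\mathcal U$, let $\alpha_x$ be the arrow of the product bisection with source $x$, if there is one, and let $\alpha x$ be its range. Let $\operatorname{dist}(x,x')$ be the least length of a word taking $x$ to $x'$, or $\infty$ if there is none. The points within a given distance of a clopen set form a clopen set.

Let $Q\subset\mathbb Z^d$ be a box. Define $\mathcal G_Q$ to be the set of pairs $(\gamma,p)\in G\times Q$ for which there is a factorisation $\gamma=\gamma_l\cdots\gamma_1$ with
$$\gamma_i\in K,\qquad p+\bar c(\gamma_i\cdots\gamma_1)\in Q\qquad(1\le i\le l).$$
We regard $(\gamma,p)$ as an arrow from $(s\gamma,p)$ to $(r\gamma,p+\bar c(\gamma))$. Then $\mathcal G_Q$ is an étale groupoid with unit space $X\times Q$. Its orbits are the *$Q$-cells*. We call $p$ the *height* of $(x,p)$. For $F\subset X\times Q$, put $F_p=\{x:(x,p)\in F\}$.

**Lemma 3.1.** *There is an integer $m(Q)$ such that, modulo multiplication by the $z_h$, at most $m(Q)$ arrows of $\mathcal G_Q$ have any given source.*

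*Proof.* We first show that the skew product $G\times_c\mathbb Z^k$ is locally finite over $X\times I$ for every finite $I\subset\mathbb Z^k$. For a singleton this is the hypothesis on $\ker c$.

For the induction step, suppose the unit space is a disjoint union of compact open sets $Y_1,Y_2$, and both restrictions are locally finite. Let $S$ be a compact symmetric set containing the units. Choose a compact set $S_2$ containing the subgroupoid generated by $S|_{Y_2}$. Then choose a compact set $S_1$ containing the subgroupoid generated by $(S\cup SS_2S)|_{Y_1}$. Splitting a product at its visits to $Y_1$ shows that $S$ generates a subgroupoid of the compact set
$$S_2\cup(S\cup S_2S)\,S_1\,(S\cup SS_2).$$

Now let $I$ be a set of representatives for the finitely many cosets of $H$ lying over $Q$. Given a factorisation as above, choose $\tilde p_0\in I$ over $p$, and let $\tilde p_i\in I$ represent $\tilde p_0+c(\gamma_i\cdots\gamma_1)$. Multiply $\gamma_i$ by $z_h$, where $h=\tilde p_i-\tilde p_{i-1}-c(\gamma_i)$. Only finitely many $h$ occur. The modified product therefore lies in a fixed compact subset of the skew product over $X\times I$. Compact sets meet source fibres in boundedly many points. $\square$

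If two partial products agree modulo the $z_h$, the segment between them can be deleted. So, up to some $z_h$, every arrow of $\mathcal G_Q$ is given by a word of length less than $m(Q)$ whose heights stay in $Q$.

It follows that cells have at most $m(Q)$ points, and that saturations of clopen sets are clopen. Hence the space $Y_Q$ of cells is compact, metrizable and zero-dimensional. This gives a gluing principle.

* **(C0)** If a neighbourhood of each $Q$-cell is given, the resulting cover of $X\times Q$ is refined by a finite partition into saturated clopen sets.

When $0\in Q$, put $\Delta_Q=\{\gamma\in\ker c:(\gamma,0)\in\mathcal G_Q\}$. This is a finite union of bisections $z_{-c(\alpha)}\alpha$, so it is a compact open principal subgroupoid of $G$. Its orbits are the *$Q$-classes* $[x]_Q$. They have the following properties.

* **(C1)** If $Q\subset Q'$, then $[x]_Q\subset[x]_{Q'}$.
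* **(C2)** If $O$ is a $Q$-cell and $p\in Q$, then $O_p$ is a union of at most $\iota$ classes for the box $Q-p$.
* **(C3)** If $f$ is locally constant, so is $x\mapsto\sum_{y\in[x]_Q}f(y)$.

For (C2), join a fixed point of $O_p$ to each of the others by an arrow of $\mathcal G_Q$. These arrows have degrees in $\bar H$. Two points for which the degrees agree modulo $H$ are joined by an arrow of degree zero.

**Lemma 3.2.** *Let $b:X\to\mathbb Z^d$ be locally constant, and put*
$$G_b=\{\gamma\in G:\bar c(\gamma)=b(r\gamma)-b(s\gamma)\}.$$
*Then $\dim_{\rm nuc}C^*(G_b)<\nu_j$.*

*Proof.* By passing to an inductive limit, it suffices to treat the open subgroupoid $G'$ generated by an alphabet contained in $G_b$. For that alphabet and a box $Q\supset b(X)$, the map $\gamma\mapsto(\gamma,b(s\gamma))$ embeds $G'$ in $\mathcal G_Q$.

As above, $G'$ therefore has finite orbits and a compact metrizable zero-dimensional orbit space $Y$. Its isotropy groups lie between $H$ and $\bar H$, so they are isomorphic to $\mathbb Z^j$. Thus $C^*(G')$ is a $C(Y)$-algebra whose fibres are matrix algebras over twisted group algebras of $\mathbb Z^j$. If $\sigma$ is trivial, they are matrix algebras over $C(\mathbb T^j)$. Apply Lemma 2.2. $\square$

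For locally constant $b$, define the clopen set
$$\operatorname{Deep}_N(b)=\{x\in X:\text{every }\gamma\in K^N\text{ with source }x\text{ lies in }G_b\}.$$
Points within distance $N'\le N$ of $\operatorname{Deep}_N(b)$ lie in $\operatorname{Deep}_{N-N'}(b)$.

## 4. Two colouring lemmas

**Lemma 4.1.** *Let $Y$ be compact, metrizable and zero-dimensional. Consider a closed, symmetric, irreflexive relation on $Y$ in which each point has fewer than $C$ neighbours. It has a locally constant proper colouring with $C$ colours.*

*Proof.* Partition $Y$ into finitely many clopen independent sets, and colour these in turn. For each colour, the points of the current set with no neighbour of that colour form an open set. These $C$ open sets cover the current set. Shrink them to a clopen partition. $\square$

**Lemma 4.2.** *Given $d,N\ge1$, there is a constant $a=a(d,N)$ with the following property. For $C\ge2$, let $\mathcal C$ be the set of colourings $\chi:\mathbb Z^d\to\{1,\dots,C\}$ that are injective on sets of diameter at most $a$. Then there are maps $\beta_0,\dots,\beta_d:\mathcal C\to\mathbb Z^d$ such that:*

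1. *$\beta_i(\chi)$ depends only on the values $\chi(p)$ with $|p|\le a(1+\log C)^a$;*
2. *for every $\chi$ there is an $i$ with $\beta_i(\chi(\,\cdot-v))=\beta_i(\chi)+v$ for all $v\in[N]$.*

*Proof.* Put $S=11^d(d+1)\cdot4d(4N+1)$, and take $a\ge5S$. All the constructions below commute with translations.

*Reducing the colours.* Write the colours in binary. Give $p$ a new colour that lists, for each $v$ with $0<|v|\le5S$, the first position at which $\chi(p)$ and $\chi(p+v)$ differ, together with the digit of $\chi(p)$ there. The new colours of $p$ and $p+v$ differ in their $v$-th entry. There are at most $(2\lceil\log_2C\rceil)^{(10S+1)^d}$ new colours.

*Choosing markers.* Process the new colours in order. A point $y$ of the current colour becomes a *marker* if there is no earlier marker within distance $S$. It then chooses radii $R_0(y),\dots,R_d(y)\in[S,2S]$ in turn, each as small as possible subject to
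$$\big|(y_l\pm R_i(y))-(y'_l\pm R_{i'}(y'))\big|>2N.\tag{4.1}$$
This is required for all coordinates $l$, all signs, and all previously chosen radii $R_{i'}(y')$ with $|y-y'|\le5S$. There are at most $11^d(d+1)$ such radii, and each excludes at most $4d(4N+1)$ values, so the choice is possible. Points of the same colour are more than $5S$ apart, so their choices do not interact.

*Assigning markers.* Every point is within distance $S$ of a marker. For each $i$, assign to $p$ the lexicographically first marker $y$ with $|p-y|\le R_i(y)$. Let $\beta_i(\chi)$ be the marker assigned to $0$. Each stage looks only to distance $5S$, so (1) holds for a suitable $a$.

Suppose that the $i$-th assignment is not constant on $[N]$. Then some cube $y+[R_i(y)]$ contains some but not all points of $[N]$. Hence $|y|\le2S+N$, and $|y_l\pm R_i(y)|\le N$ for some coordinate $l$ and some sign. If this happened for all $d+1$ values of $i$, two of them would share the coordinate $l$, contradicting (4.1). So some assignment is constant on $[N]$, which is (2). $\square$

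## 5. Approximation away from additional isotropy

For a clopen set $Z\subset X$, let $\mathcal B(K,Z)$ be the set of $a\in C_c(G)$ that are supported in $K\cap G|_Z$ and satisfy $\sup|a|\le1$.

**Proposition 5.1.** *Let $H$ and $K$ be as in Section 3, and let $q\in\mathbb N$ and $\varepsilon>0$. There is a compact set $K^*\subset G$ with the following property. Let $Z\subset X$ be clopen, and suppose that every isotropy arrow in $K^*\cap G|_Z$ has $\bar c=0$. Then any $q$ elements of $\mathcal B(K,Z)$ are $(\nu_j(d+3),\varepsilon)$-approximable in $C^*(G|_Z)$.*

It is essential for Section 6 that $K^*$ depends neither on $Z$ nor on the $q$ elements.

*Proof.* If $d=0$, apply Lemma 3.2 to $G|_Z$. So assume $d\ge1$.

Approximate the given functions uniformly by locally constant functions with values in a fixed finite subset of the unit disc. Split their level sets along the members of the alphabet. Each function is then close in norm to a linear combination of boundedly many indicator functions of bisections, with coefficients of modulus at most one.

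After changing $q$ and $\varepsilon$, it therefore suffices to approximate $\{1_U:U\in\mathcal U\}$, where $\mathcal U$ is any alphabet for $G|_Z$ with at most $q$ members and with union $K\cap G|_Z$.

Choose an integer $\kappa\ge1$ bounding $|\bar c|$ on $K$. The numbers $m(Q)$ for $G$ also work for $G|_Z$. Every constant below depends only on $d,\iota,q,\kappa,\varepsilon$ and the function $m$.

### Step 0. Constants

Choose the following in order.

**(a)** Take an integer $n>10/\varepsilon$ and a cube $B$ centred at $0$, with $\ell$ points on each side. Here $\ell$ is large in terms of $n,d,\kappa,\varepsilon$, as specified in Step 6. Put
$$L=2n\ell,\qquad\delta=|B|^{-1},\qquad N=\max(\ell,m(B)).$$
Fix a finite set $\mathbb T_\delta\subset\mathbb T$ whose open $\delta$-neighbourhood is $\mathbb T$. Let $\vartheta$ bound the number of types defined in Step 1. This bound depends only on $q$, $m(B)$ and $|\mathbb T_\delta|$.

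**(b)** For integers $R,J$, put $\Omega=[R+7\kappa N]$. Call $\xi:\Omega\to\{1,\dots,J\}$ *good* if it attains its minimum at exactly one point, and that point lies in $[R-7\kappa N]$. For $v\in(\mathbb Z/L)^d$, define
$$\Psi_v(\xi)=\begin{cases}1&\text{if $\xi$ is good and its minimiser is congruent to $v$},\\-1&\text{if $\xi$ is not good},\\0&\text{otherwise.}\end{cases}$$
Choose $R$, and then $J$, so large that every $\Psi_v$ has mean at least $1/(2L^d)$ for uniformly random $\xi$. This is possible because ties become improbable as $J\to\infty$, and a unique minimiser is uniformly distributed on $\Omega$.

**(c)** Put
$$C_1=m(\Omega)|\Omega|,\qquad\Gamma=4m(\Omega)\,\iota|\Omega|\vartheta L^d,\qquad M=2L^dC_1|\Omega|\Gamma.$$

**(d)** Let $a=a(d,\kappa N)$ be given by Lemma 4.2. Choose an integer $\rho\ge a$ such that
$$a(1+\log C_2)^a\le\rho-\kappa N,\qquad\text{where } C_2=\iota q^{3N}\vartheta M(2\rho+1)^{2d}.$$
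This is possible because $C_2$ is polynomial in $\rho$.

**(e)** Put
$$B_1=[2\rho+3\kappa N],\quad B_2=B_1+\Omega,\quad B_3=B_2+\Omega+B,\quad B_4=B_3+B.$$

Finally put $K^*=K^{m(\Omega)+m([\rho])}$. Given $Z$, we now write $G,X,K$ for $G|_Z,Z,K\cap G|_Z$. The hypothesis on $Z$ gives:
$$\text{no $\Omega$-cell or $[\rho]$-cell contains both $(x,p)$ and $(x,p')$ with $p\ne p'$.}\tag{5.1}$$

### Step 1. Types

Let $\Delta=\Delta_{B_4}$. By Lemma 4.1 there is a locally constant $\chi:X\to\mathbb N$ that is injective on each $\Delta$-orbit. Let $o_x\in\Delta$ be the arrow to $x$ from the point of its orbit where $\chi$ is least. It depends continuously on $x$.

Write $\tilde\gamma=(1,\gamma)$ in the central extension $\mathbb T\times_\sigma G$. For $U\in\mathcal U$ and $x\in s(U)$, let $\mu_U(x)$ be the $\mathbb T$-coordinate of $\tilde o_{Ux}^{\,-1}\tilde U_x\tilde o_x$. Approximate $\mu_U$ within $\delta$ by a locally constant $\mathbb T_\delta$-valued function. Let $\mu(x)$ be the list of these approximate values, over all $U$ defined at $x$. If $\sigma$ is trivial, $\mu$ can be ignored.

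The *type* $\tau(x)$ records:

* which words $\alpha$ of length at most $m(B)$ are defined at $x$;
* the values $\mu(\alpha x)$ for these words;
* the pairs $\alpha,\alpha'$ of these words with $\chi(\alpha x)=\chi(\alpha'x)$.

The function $\tau$ is locally constant. Only equalities between values of $\chi$ are recorded, so the number of types is bounded as claimed in (a).

Define
$$W=\{x:[x]_{B_1}\text{ contains at least $M$ points of type }\tau(x)\}.$$
Put $W_t=W\cap\tau^{-1}(t)$ and $T_0=X\setminus W$. These sets are clopen by (C3).

### Step 2. Markers near $T_0$

**Claim 1.** *There are locally constant maps $b_0,\dots,b_d:X\to\mathbb Z^d$ such that every point within distance $2N$ of $T_0$ lies in some $\operatorname{Deep}_N(b_i)$.*

Let $T$ be the set of points within distance $3N$ of $T_0$. Consider the points of $T$ in one $[2\rho]$-class. Each has the form $\alpha x$, with $x\in T_0$ and $\alpha$ a word of length $3N$. For fixed $\alpha$, conjugation by $\alpha$ shows that the corresponding points $x$ lie in a single $B_1$-class. That class contains at most $\vartheta M$ points of $T_0$. So a $[2\rho]$-class contains at most $q^{3N}\vartheta M$ points of $T$.

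Declare the $[\rho]$-cells of $(x,p)$ and $(x,p')$ adjacent when $x\in T$ and $p\ne p'$. This is a closed relation on $Y_{[\rho]}$, and it is irreflexive by (5.1). By (C1), (C2) and the preceding count, each cell has fewer than $C_2$ neighbours. Colour the cells with $C_2$ colours by Lemma 4.1.

For $x\in T$, let $\chi_x$ be the periodic extension to $\mathbb Z^d$ of the injective map sending $p\in[\rho]$ to the colour of the cell of $(x,p)$. Put $b_i(x)=\beta_i(\chi_x)$ on $T$, and $b_i=0$ elsewhere.

Suppose $\operatorname{dist}(x,T_0)\le2N$, and let $\gamma\in K^N$ go from $x$ to $x'$. Then $x'\in T$, and
$$\chi_{x'}(p)=\chi_x(p-\bar c(\gamma))\qquad(|p|\le\rho-\kappa N).$$
By (d), $b_i(x')=\beta_i(\chi_x(\,\cdot-\bar c(\gamma)))$. Lemma 4.2(2) gives one $i$ for which this equals $b_i(x)+\bar c(\gamma)$ for all such $\gamma$. This proves Claim 1.

### Step 3. Pseudorandom markers on $W$

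**Claim 2.** *There is a locally constant map $b:X\to\mathbb Z^d$ with the following property. Let $p_0\in B$, let $S$ be a $(B_3-p_0)$-class, let $t$ be a type, and let $v\in(\mathbb Z/L)^d$. Then*
$$\big|(S\cap W_t)\setminus\operatorname{Deep}_{7N}(b)\big|\le\big|\{x\in S\cap W_t\cap\operatorname{Deep}_{7N}(b):b(x)\equiv v\}\big|.\tag{5.2}$$

We shall construct a locally constant labelling $Y_\Omega\to\{1,\dots,J\}$. Let $\xi_x(p)$ be the label of the $\Omega$-cell of $(x,p)$. Let $b(x)$ be the lexicographically first minimiser of $\xi_x$ on $[R]$.

If $\gamma\in K^{7N}$ goes from $x$ to $x'$, then $\xi_{x'}(p)=\xi_x(p-\bar c(\gamma))$ for $p\in[R]$. Hence $x\in\operatorname{Deep}_{7N}(b)$ whenever $\xi_x$ is good. It therefore suffices to arrange that
$$\sum_{x\in S\cap W_t}\Psi_v(\xi_x)\ge0.\tag{5.3}$$

By (5.1) and Lemma 4.1, we can colour $Y_\Omega$ continuously with $C_1$ colours so that, for each $x$, the cells of the points $(x,p)$, $p\in\Omega$, have distinct colours. We assign labels to one colour at a time.

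Let $\Psi_v^i(x)$ be the mean of $\Psi_v(\xi_x)$ when the coordinates of colours $1,\dots,i$ have their assigned labels and the others are independent and uniform. We choose the labels of colour $i$ so that
$$\Bigg|\sum_{\substack{x\in S'\cap W_t\\(x,p)\text{ has colour }i}}\big(\Psi_v^i(x)-\Psi_v^{i-1}(x)\big)\Bigg|\le\Gamma\tag{5.4}$$
for all $p\in\Omega$, all $(B_2-p)$-classes $S'$, and all $t$ and $v$.

Fix a $B_2$-cell $O$. By (C2), the sums in (5.4) with $S'\times\{p\}\subset O$ form a vector of dimension $d_0\le\iota|\Omega|\vartheta L^d$. Each summand involves exactly one new label, namely that of the cell of $(x,p)$. The vector therefore has the form
$$\sum_P\mathbf u(P,\lambda_P),$$
where $P$ runs over the $\Omega$-cells of colour $i$ in $O$, and $\lambda_P$ is the label of $P$. Moreover,
$$\|\mathbf u(P,\lambda)\|_\infty\le2m(\Omega),\qquad\sum_{\lambda=1}^J\mathbf u(P,\lambda)=0.$$

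Consider the families of probability vectors $(y_{P,\lambda})_\lambda$ satisfying $\sum_{P,\lambda}y_{P,\lambda}\mathbf u(P,\lambda)=0$. They form a polytope, which contains the uniform family. At a vertex, the number of nonzero coordinates is at most the number of defining equations, which is $d_0$ plus the number of cells $P$. So all but at most $d_0$ of the probability vectors are point masses. Replacing the remaining ones by point masses changes the sum by at most $4m(\Omega)d_0\le\Gamma$ in each coordinate. This gives (5.4) on $O$.

Extend these finitely many labels to a locally constant labelling of the cells of colour $i$. By (C3), (5.4) persists on a neighbourhood of $O$. The sums belonging to a $B_2$-cell involve new labels only inside that cell, so we can glue by (C0). This completes stage $i$.

Now take $S$ as in the claim. For $p\in\Omega$ we have
$$B_1\subset B_2-p\subset B_3-p_0.$$
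So $S$ is a union of $(B_2-p)$-classes, and each of these that meets $W_t$ does so in at least $M$ points. At most $|S\cap W_t|/M$ of them meet $W_t$. Summing (5.4) over these classes, and then over $p$ and $i$, gives
$$\sum_{x\in S\cap W_t}\Psi_v(\xi_x)\ge|S\cap W_t|\Big(\frac1{2L^d}-\frac{C_1|\Omega|\Gamma}M\Big)=0.$$
This proves Claim 2.

### Step 4. From counting to partial isometries

**Claim 3.** *Let $F,F'\subset X\times B$ be clopen unions of $B$-cells. Suppose that*
$$|F_p\cap S\cap\tau^{-1}(t)|\le|F'_p\cap S\cap\tau^{-1}(t)|$$
*for all $p\in B$, all $(B_3-p)$-classes $S$, and all types $t$. Then there are partial isometries $v_p\in C^*(G)$, for $p\in B$, with $v_p^*v_p=1_{F_p}$ and $v_pv_p^*\le1_{F'_p}$, such that*
$$\|v_{p+\bar c(U)}1_U-1_Uv_p\|\le2\delta\qquad(U\in\mathcal U;\ p,\,p+\bar c(U)\in B).\tag{5.5}$$

Call two $B$-cells $P,P'$ *linked* if they contain points $(x,p)$ and $(x',p)$ such that $\tau(x)=\tau(x')$ and some $\eta\in\Delta_{B_3-p}$ goes from $x$ to $x'$. We first show that linked cells are isomorphic.

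Consider words $\alpha$ of length at most $m(B)$ whose heights, starting from $p$, stay in $B$. The same such words are defined at $x$ and at $x'$. If $\alpha$ ends at height $p'$, then
$$\alpha_{x'}\,\eta\,\alpha_x^{-1}\in\Delta_{B_3-p'}\subset\Delta$$
goes from $\alpha x$ to $\alpha x'$.

If $\alpha x=\alpha'x$, then $\alpha x'$ and $\alpha'x'$ thus lie in one $\Delta$-orbit. They have the same $\chi$-value, because $\tau(x)=\tau(x')$, so they are equal. By symmetry, the converse also holds.

It follows that $(\alpha x,p')\mapsto(\alpha x',p')$ is a well-defined bijection $P\to P'$. It preserves heights and $\mu$. Every point of $P$ is reached by a word of length less than $m(B)$, so the bijection also intertwines the partial actions of the letters on $P$ and $P'$.

Fix a $B_3$-cell $O$. The hypothesis gives an injection $F\cap O\to F'\cap O$ that sends each $B$-cell into the union of the cells linked to it. Linked cells have equal size. So any collection of cells in $F\cap O$ is linked to at least as many cells in $F'\cap O$, as one sees by treating each size separately. Hall's theorem matches the cells of $F\cap O$ injectively to linked cells of $F'\cap O$.

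Using the bijections above and (2.1), we obtain finite sets $\Phi_p\subset\Delta_{B_3-p}$ with the following properties over $O$:
$$\begin{gathered}\Phi_p\text{ is a bisection},\quad s(\Phi_p)=F_p,\quad r(\Phi_p)\subset F'_p,\quad\mu\circ r=\mu\circ s\text{ on }\Phi_p,\\ \Phi_{p+\bar c(U)}U=U\Phi_p\quad\text{whenever }p,\,p+\bar c(U)\in B.\end{gathered}\tag{5.6}$$
Extend each $\Phi_p$ to a compact open bisection in $\Delta_{B_3-p}$ without adding arrows over $O$. Each condition in (5.6) then fails only on a compact set lying over cells other than $O$. So (5.6) holds over a neighbourhood of $O$. Gluing by (C0), we obtain compact open bisections $\Phi_p$ satisfying (5.6) everywhere.

Lift each $\eta\in\Delta$ to $\hat\eta=\tilde o_{r\eta}\tilde o_{s\eta}^{\,-1}\in\mathbb T\times_\sigma G$. Let $v_p$ be the function on $\Phi_p$ given by the $\mathbb T$-coordinate of $\hat\eta$.

To check (5.5), let $\eta\in\Phi_p$ go from $x$ to $x'$, and let $\eta'\in\Phi_{p+\bar c(U)}$ go from $Ux$ to $Ux'$. By (2.1),
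$$o_{Ux}^{-1}U_xo_x=o_{Ux'}^{-1}U_{x'}o_{x'}.$$
Hence $\tilde U_{x'}\hat\eta$ and $\hat\eta'\tilde U_x$ differ by the scalar $\mu_U(x')/\mu_U(x)$. This is within $2\delta$ of $1$, because $\mu(x)=\mu(x')$. The two terms in (5.5) are supported on the same bisection, so (5.5) follows. This proves Claim 3.

### Step 5. Absorbing the uncovered set

Abbreviate $\operatorname{Deep}_{l}(b)$ to $\operatorname{Deep}_l$. Put
$$E_0=\{x:\operatorname{dist}(x,T_0)>2N\}\setminus\operatorname{Deep}_{4N},\qquad E=\{x:\operatorname{dist}(x,E_0)\le N\}.$$
Then $E$ is disjoint from $\operatorname{Deep}_{5N}$. Define locally constant functions $e,f:X\to[0,1]$ by
$$e(x)=\max\Big(0,1-\frac{\operatorname{dist}(x,E_0)}N\Big),$$
$$f(x)=\frac{\min_{y\in L\mathbb Z}|b(x)_1-y|}{n\ell}\cdot\min\Big(1,\frac{\operatorname{dist}(x,X\setminus\operatorname{Deep}_{5N})}N\Big).$$
They are supported in $E$ and $\operatorname{Deep}_{5N}$ respectively, and both are $(\kappa+1)/\ell$-slow on $K$. We shall construct an almost central unitary that almost conjugates $f$ to $f+e$.

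Let $F$ be the union of the $B$-cells meeting $E\times B$. Since $m(B)\le N$, we have
$$E\subset F_p\subset W\setminus\operatorname{Deep}_{7N}\qquad(p\in B).$$
For $1\le i\le n$, let $F^i$ be the union of the $B$-cells contained in
$$\{(x,p):x\in\operatorname{Deep}_{6N},\ b(x)\equiv p+(i\ell,0,\dots,0)\bmod L\}.$$
The set $F^i$ is clopen. It contains every $(x,p)$ with $x\in\operatorname{Deep}_{7N}$ that satisfies the congruence. By (5.2), Claim 3 applies to $F$ and $F^i$, and gives partial isometries $v_{i,p}$.

The sets $F^i_p$, for distinct pairs $(i,p)$, are disjoint from one another and from $E$. So the $v_{i,p}$ have mutually orthogonal ranges. Define contractions
$$V_0=1,\qquad V_i=|B|^{-1/2}\sum_{p\in B}v_{i,p}\quad(1\le i\le n).$$
In $[V_i,1_U]$, pair the terms using (5.5). Two sums remain, each involving at most $d\kappa|B|/\ell$ of the $v_{i,p}$. Orthogonality of their ranges gives
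$$\|[V_i,1_U]\|\le2|B|^{-1/2}+2(d\kappa/\ell)^{1/2}.\tag{5.7}$$
The row $\mathbf x=(V_01_E,\dots,V_n1_E)$ satisfies $\mathbf x^*\mathbf x=1_E\otimes1_{n+1}$.

For $0\le\lambda\le1$, put $a_\lambda=\operatorname{diag}(\lambda,\frac1n,\frac2n,\dots,1)\in M_{n+1}$. There is a Lipschitz path of unitaries $w(\lambda)$, depending only on $n$, with
$$w(0)=1,\qquad\|w(\lambda)a_0w(\lambda)^*-a_\lambda\|\le3/n.\tag{5.8}$$
Indeed, let $\pi_i$ be the permutation matrix of the cycle $(0\ 1\ \cdots\ i)$. Then $\|\pi_ia_0\pi_i^*-a_{i/n}\|\le1/n$, and $\pi_{i+1}$ is $\pi_i$ times the transposition $(i\ \ i+1)$. On $[i/n,(i+1)/n]$, let $w$ be $\pi_i$ times a path from the identity to this transposition, through unitaries acting only on those two coordinates. Conjugation by these unitaries moves $a_0$ by at most $1/n$, which gives (5.8).

Define the unitary
$$u=1+\mathbf x\,(w(e)-1)\,\mathbf x^*=1+\sum_{i,l=0}^nV_i\,(w(e)-1)_{il}\,V_l^*.\tag{5.9}$$
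The second equality holds because $w(e)=1$ off $E$.

Let $f'$ equal $i/n$ on $\bigcup_pF^i_p$ for each $i$, and equal $f$ elsewhere. Then $\|f-f'\|\le1/n$ and $f'\mathbf x=\mathbf xa_0$. Consequently
$$uf'u^*=f'+\mathbf x\big(w(e)a_0w(e)^*-a_0\big)\mathbf x^*.$$
Since $\mathbf x(a_e-a_0)\mathbf x^*=e$, (5.8) gives
$$\|ufu^*-(f+e)\|\le5/n.\tag{5.10}$$

### Step 6. Conclusion

Put $b_{d+1}=b$. For $0\le i\le d+1$, define
$$g_i=\max\Big(0,1-\frac{\operatorname{dist}(\,\cdot\,,\operatorname{Deep}_N(b_i))}N\Big),\qquad h_i=(1-f-e)\,g_i\prod_{l<i}(1-g_l).$$
Off $E_0$, some $g_i$ equals $1$, by Claim 1 and the definition of $E_0$. On $E_0$ we have $1-f-e=0$. Therefore
$$f+e+\sum_{i=0}^{d+1}h_i=1.$$

Consider the $d+3$ c.p.c. maps
$$\theta(y)=uf^{1/2}yf^{1/2}u^*,\qquad\theta_i(y)=h_i^{1/2}yh_i^{1/2}\quad(0\le i\le d+1).$$
The function $f$ is supported in $\operatorname{Deep}_1(b)$, and $h_i$ is supported in $\operatorname{Deep}_1(b_i)$. So for $U\in\mathcal U$,
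$$\theta(1_U)\in uC^*(G_b)u^*,\qquad\theta_i(1_U)\in C^*(G_{b_i}).$$
By Lemma 3.2, all these algebras have nuclear dimension less than $\nu_j$.

Write $o(1)$ for a bound that depends only on $n,d,\kappa,\ell$ and tends to zero as $\ell\to\infty$. The functions $e,f,h_i$ are $o(1)$-slow. By (5.7) and (5.9), $\|[u,1_U]\|=o(1)$. Hence (2.2) and (5.10) give
$$\Big\|1_U-\theta(1_U)-\sum_i\theta_i(1_U)\Big\|\le\frac5n+o(1).$$
In Step 0(a), choose $\ell$ so that the last term is less than $\varepsilon/2$. The proposition now follows from (A1) and (A2). $\square$

## 6. Induction on the rank of the isotropy

For compact $K\subset G$, let $P_j(K)$ be the closed set of those $x\in X$ for which $c(K\cap G_x^x)$ spans a subspace of $\mathbb Q^k$ of dimension at least $j$. Put
$$n_j=\sum_{i=0}^{j-1}\nu_i(k-i+3).$$

**Proposition 6.1.** *Let $0\le j\le k+1$. For every compact open $K\subset G$, every $q\in\mathbb N$ and every $\varepsilon>0$, there is a compact set $K^*\subset G$ with the following property. If $Z$ is clopen and disjoint from $P_j(K^*)$, then any $q$ elements of $\mathcal B(K,Z)$ are $(n_j,\varepsilon)$-approximable in $C^*(G)$.*

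We first describe the groupoids to which Proposition 5.1 will be applied. For a subgroup $H\le\mathbb Z^k$ with basis $h_1,\dots,h_j$, put
$$X_H=\{x\in X:H\subset c(G_x^x)\}.$$
This set is invariant, but it need not be closed. For $x\in X_H$, let $z_h(x)$ be the isotropy arrow at $x$ of degree $h$. Give $X_H$ the topology induced by
$$x\mapsto(x,z_{h_1}(x),\dots,z_{h_j}(x))\in X\times G^j.$$
The image is closed, so $X_H$ is locally compact and zero-dimensional. The inclusion $X_H\to X$ is continuous. Since conjugation is continuous, compact open bisections of $G$ act by homeomorphisms between clopen subsets of $X_H$.

Let $P\subset X_H$ be compact and open. Then $P$ is closed in $X$, and its two topologies agree. For every compact open bisection $U$, the set $\{x\in P\cap s(U):Ux\in P\}$ is clopen in $P$. It follows that:

* **(P1)** $G|_P$ is an admissible étale groupoid in which $H$ is central.
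* **(P2)** Every arrow of $G|_P$ has a neighbourhood in $G$ on which $s\gamma\in P$ if and only if $r\gamma\in P$.

*Proof of Proposition 6.1.* For $j=0$ the set $Z$ is empty, and there is nothing to prove. Assume the statement for some $j\le k$, and let $K,q,\varepsilon$ be given. We may assume that $K$ is symmetric and contains $X$. Distances refer to $K$.

Let $K_1$ be supplied by the statement for $j$, applied to $K,q,\varepsilon/3$. Fix an integer $N$, large in terms of $K,k,\varepsilon$.

*Choice of $K^*$.* Let $V$ run over the finitely many $j$-dimensional subspaces spanned by subsets of $c(K_1)$. Let $H_V$ be the intersection of the subgroups generated by those subsets that span $V$. It has rank $j$.

Fix one such subset. The points having isotropy arrows in $K_1$ of all its degrees form a compact set. By (2.1) and compactness, these arrows depend continuously on the point. Each $z_h(x)$ with $h\in H_V$ is a fixed word in them, so the set is compact in $X_{H_V}$. We can therefore choose compact open sets $P_V^0\subset X_{H_V}$ with
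$$P_j(K_1)\subset\bigcup_VP_V^0.$$

Let $P_V$ and $P_V^+$ be the sets of points within distance $N$ and $N+1$ of $P_V^0$, respectively. They are compact and open in $X_{H_V}$. The function
$$f_V=\max(0,1-\operatorname{dist}(\,\cdot\,,P_V^0)/N)$$
is locally constant on $X_{H_V}$.

Apply Proposition 5.1 to $G|_{P_V}$ and $H_V$, with parameters $q,\varepsilon/3$ and an alphabet covering $K\cap G|_{P_V}$. This gives a compact set $K_V^*$. Let $K^*$ be the union of the sets $K_V^*$ and the sets $z_h(P_V^+)$, where $h$ runs over a basis of $H_V$.

*An extension.* Let $Z$ be clopen and disjoint from $P_{j+1}(K^*)$. Let $\mathcal F\subset\mathcal B(K,Z)$ have at most $q$ elements. By the choice of $K^*$, the closed sets $Z\cap P_V^+$ are pairwise disjoint. Moreover, each $Z\cap P_V$ satisfies the hypothesis of Proposition 5.1 for $K_V^*$.

Put
$$P=\bigcup_V(Z\cap P_V),\qquad G'=G|_{Z\setminus P}\cup\bigcup_VG|_{Z\cap P_V}.$$
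By (P2), $G'$ is an open subgroupoid of $G$. The set $P$ is closed and $G'$-invariant, so there is an exact sequence
$$0\to C^*(G|_{Z\setminus P})\to C^*(G')\to\bigoplus_VC^*(G|_{Z\cap P_V})\to0.\tag{6.1}$$

*A cutoff function.* Choose a locally constant $f:Z\to[0,1]$ that equals $f_V$ on each $Z\cap P_V^+$. Every $\gamma\in K\cap G|_Z$ with an endpoint in $P$ has two properties:

1. $|f(r\gamma)-f(s\gamma)|\le1/N$;
2. either $\gamma\in G'$, or $f$ vanishes at both endpoints of $\gamma$.

These are open conditions. By compactness, they hold for all $\gamma\in K\cap G|_Z$ with an endpoint in some clopen neighbourhood $O\subset Z$ of $P$. Let $K'$ be the set of those arrows for which, in addition, $f$ is nonzero at some endpoint. Then $K'$ is a compact open subset of $G'$.

Choose a quasicentral approximate unit $(1_Z-t_l)$ for the ideal in (6.1). We may take it in the convex hull of the projections $1_Y$, where $Y$ is clopen and $Z\setminus O\subset Y\subset Z\setminus P$. Then $t_l$ is locally constant, equals $1$ on $P$, and vanishes off $O$.

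Since $\|[t_l,1_{K'}]\|\to0$, the function $g=ft_l$ is $2/N$-slow on $K\cap G|_Z$ for large $l$. It equals $1$ on $Z\cap P_j(K_1)$.

*The two pieces.* For $a\in\mathcal F$, the element $af1_O$ is supported in $K'$, so it lies in $C^*(G')$. By Proposition 5.1, the images of these elements in the direct sum in (6.1) are $(\nu_j(k-j+3),\varepsilon/3)$-approximable. By Lemma 2.1, so is $\mathcal Fg=\mathcal Ff1_Ot_l$ for large $l$.

The elements $(1-g)^{1/2}a(1-g)^{1/2}$ lie in $\mathcal B(K,Z')$, where $Z'=\{x\in Z:g(x)\ne1\}$. This clopen set is disjoint from $P_j(K_1)$. So these elements are $(n_j,\varepsilon/3)$-approximable by the induction hypothesis.

By (2.2),
$$g^{1/2}ag^{1/2}\approx ag,\qquad(1-g)^{1/2}a(1-g)^{1/2}\approx a(1-g),$$
with errors at most $N^{-1/2}$ times a constant depending only on $K$. For $N$ large enough, (A1) and (A2) show that $\mathcal F$ is $(n_{j+1},\varepsilon)$-approximable. $\square$

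The set $P_{k+1}(K^*)$ is always empty, so for $j=k+1$ we may take $Z=X$. Also
$$\sum_{j=0}^k(j+1)(k-j+3)=D(k),$$
so $n_{k+1}$ is $D(k)$ in the untwisted case and $2D(k)$ otherwise. This proves Theorem A for compact zero-dimensional $X$.

If $X$ is zero-dimensional but not compact, then $C^*(G)$ is the inductive limit of the algebras $C^*(G|_Z)$ over compact open sets $Z$. The same bound follows.

## 7. Unit spaces of positive dimension

Now let $\dim X=D<\infty$, and put $A=C^*(G)$. We use $D+1$ zero-dimensional extensions of $X$, in the spirit of the small-boundary methods of [Sz]. The sum and separation theorems of dimension theory used below are in [En, Chapter 1].

**An invariant decomposition.** Let $F\subset X$ be invariant with $\dim F\le i$. Choose a countable base of $F$ whose relative boundaries have dimension at most $i-1$. Let $F'$ be the saturation of the union of these boundaries.

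Countably many open bisections cover $G$. So $F'$ is a countable union of $F_\sigma$ subsets of $F$, each of dimension at most $i-1$. By the sum theorem, $\dim F'\le i-1$. The invariant set $F\setminus F'$ has dimension at most zero. By induction,
$$X=X_0\cup\dots\cup X_D$$
with each $X_i$ invariant and of dimension at most zero.

**Zero-dimensional extensions.** The relatively compact sets $S\subset X$ with $\partial S\cap X_i=\emptyset$ form a ring of sets. By the separation theorem, this ring contains a base for $X$. It is closed under $S\mapsto US$ whenever $U$ is an open bisection and $\overline S\subset s(U)$.

Choose a countable subring $\mathcal R_i$ that contains a base and is closed under these operations for a countable symmetric family of bisections covering $G$. Let $\hat X_i$ be its Stone space. Thus $C_0(\hat X_i)$ is the closed span in $\ell^\infty(X)$ of the functions $1_S$ with $S\in\mathcal R_i$.

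This algebra contains $C_0(X)$ nondegenerately, so there is a proper surjection $\hat X_i\to X$. The operations $S\mapsto US$ define an action of $G$ on $\hat X_i$. Pull back $c$ and $\sigma$ to $G\ltimes\hat X_i$. This groupoid is admissible, since its projection to $G$ is proper and is injective on isotropy groups.

By Section 6, the algebra $A_i=C^*(G\ltimes\hat X_i)$ has nuclear dimension less than $n_{k+1}$. It contains $A$, and it is the closed span of the elements $a1_S$ with $a\in C_c(G)$ and $S\in\mathcal R_i$.

**Returning to $A$.** Choose increasing compact symmetric sets $K_N$ whose interiors cover $G$. Let $P_{i,N}$ be the union of the boundaries of the first $N$ members of $\mathcal R_i$.

The points within $N$ steps of $P_{i,N}$, using arrows of $K_N$, form a compact set disjoint from $X_i$. These $D+1$ compact sets have empty intersection. So they have open neighbourhoods $O_0,\dots,O_D$ with empty intersection.

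Fix $i$. Working downwards from $O^N=O_i$, choose open sets $O^l$ such that:

* $O^l$ contains all points within $l$ steps of $P_{i,N}$;
* $O^{l+1}$ contains $\overline{O^l}$ and all its $K_N$-neighbours.

This is possible because the points of an open set whose $K_N$-neighbours all lie in that set form an open set.

For $0\le l<N$, take a continuous function $X\to[0,1]$ equal to $0$ on $\overline{O^l}$ and to $1$ off $O^{l+1}$. The average $f_i$ of these $N$ functions is $2/N$-slow on $K_N$. It vanishes on $P_{i,N}$ and equals $1$ off $O_i$. Hence $\sum_if_i\ge1$, and we can put $g_{i,N}=f_i/\sum_lf_l$.

The sequence $(g_{i,N})_N$ asymptotically commutes with $A_i$. For each $S\in\mathcal R_i$, the function $1_Sg_{i,N}$ is eventually continuous on $X$. Therefore
$$\Theta_i:A_i\to\ell^\infty(A)/c_0(A),\qquad\Theta_i(y)=(yg_{i,N})_N,$$
defined first on the dense span above, is a c.p.c. order zero map. Moreover, $\sum_i\Theta_i(a)=a$ for $a\in A$.

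Given a finite subset of $A$, take $(n_{k+1},\varepsilon)$-approximations of it in each $A_i$. Compose their order zero maps with $\Theta_i$, lift by (A3), and evaluate at a large $N$. The set is then $((D+1)n_{k+1},(D+1)\varepsilon)$-approximable in $A$. This proves Theorem A. $\square$

## 8. Applications

*Proof of Theorem B.* By [FMY], $C^*(\Lambda)$ is the C\*-algebra of the boundary-path groupoid $G_\Lambda$. This is a second countable Hausdorff étale groupoid with zero-dimensional unit space. It is covered by the compact open bisections
$$Z(\lambda,\mu)=\{(\lambda x,d(\lambda)-d(\mu),\mu x):x\in s(\lambda)\partial\Lambda\},\qquad s(\lambda)=s(\mu),$$
where $d$ now denotes the degree functor. The middle coordinate is a continuous homomorphism $c$ with principal kernel.

A compact subset of $\ker c$ is covered by finitely many sets $Z(\lambda,\mu)$ with $d(\lambda)=d(\mu)$. By [RSY, Lemma 3.2], the paths involved lie in a finite set $\Pi$ with the following property. Suppose $(\lambda,\mu)$ and $(\lambda',\mu')$ are pairs in $\Pi$, each having a common degree and source. If $\mu\alpha=\lambda'\beta$ is a minimal common extension, then $\lambda\alpha,\mu'\beta\in\Pi$.

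The product $Z(\lambda,\mu)Z(\lambda',\mu')$ is the union of the corresponding sets $Z(\lambda\alpha,\mu'\beta)$. Hence the union of the sets $Z(\lambda,\mu)$ over all such pairs in $\Pi$ is a compact subgroupoid. So $\ker c$ is locally finite, and Theorem A applies.

For row-finite $\Lambda$ without sources, each twisted $k$-graph algebra is $C^*(G_\Lambda,\sigma)$ for a continuous $2$-cocycle $\sigma$ [KPS]. Theorem A applies again. $\square$

*Proof of Corollary C.* A simple separable non-elementary C\*-algebra of finite nuclear dimension is $\mathcal Z$-stable [Wi, Ti] and has nuclear dimension at most one [CETWW, CE]. Nuclear twisted étale groupoid algebras satisfy the UCT [BL]. So the classification theorem applies; see [EGLN] and [TWW, Section 6].

Let $A=C^*(\Lambda)$ with $\Lambda$ row-finite and locally convex. A faithful graph trace gives a faithful densely defined trace on $A$ [PRS, Proposition 3.8]. Every unital corner is then stably finite and classifiable, and hence approximately subhomogeneous [TWW, Section 6].

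Conversely, a tracial state on a nonzero unital corner extends to a densely defined lower semicontinuous trace on $A$. This trace is faithful by simplicity, and so gives a faithful graph trace [PRS, Lemma 3.4]. If there is no faithful graph trace, the corners are therefore traceless, nuclear and $\mathcal Z$-stable. They are purely infinite by [Rø], so $A$ is a Kirchberg algebra. $\square$

Theorem A also gives the bound $D(k)(\dim X+1)-1$ in the following cases, for any second countable locally compact Hausdorff space $X$.

1. **Commuting local homeomorphisms $T_1,\dots,T_k$ of $X$.** In the Deaconu–Renault groupoid, $\ker c$ is the increasing union of the open relations $\{(x,y):T^nx=T^ny\}$. Each has compact restriction to every compact subset of $X$.
2. **Partial actions of $\mathbb Z^k$ on $X$.** Here $\ker c=X$.
3. **Actions of a countable group with a locally finite normal subgroup that acts freely and has quotient $\mathbb Z^k$.** Here $\ker c$ is the transformation groupoid of that subgroup.
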